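\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\pmat}[1]{\begin{pmatrix}#1\end{pmatrix}}

\title{Distance-regular covers with any group\\ and unbalanced new eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A distance-regular antipodal cover of a complete graph has two new eigenvalues. We show that its covering group can be any nontrivial finite group, and that fixing the group places no bound on the ratio of these eigenvalues. More precisely, for each such group $G$ and each $a$ in an infinite arithmetic progression depending on $G$, there are infinitely many $t$ for which the complete graph on $t(at+a-1)$ vertices has a regular distance-regular cover with group $G$ and new eigenvalues $at-1$ and $-t-1$. We also show that every sufficiently divisible integer is the weight of a weighing matrix over $G$.
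\end{abstract}

\section{Introduction}
In 1992, Godsil and Hensel \cite{GH} showed that a connected cover of $K_n$ is distance-regular and antipodal (a \textbf{drackn}) exactly when it has two new eigenvalues $\theta>0>\tau$. Godsil, Levit and Silina \cite{GLS} took this property as the definition of a \textbf{two-eigenvalue cover}, and asked whether the methods that produce such covers of index two can be extended to larger index. We take up this question for covers of complete graphs, where we prescribe both the covering group and the ratio of the new eigenvalues.

Our main result is Theorem \ref{main}. For every nontrivial finite group $G$ and every $a$ in an arithmetic progression, it gives infinitely many regular drackns with group $G$ and $\theta+1=-a(\tau+1)$. Most of the work lies in constructing generalized Hadamard matrices over $G$ with orders in prescribed residue classes, and weighing matrices over $G$ with prescribed weights. We use the weighing matrices to build two sparse gain graphs whose eigenvalues differ by one, and the Hadamard matrices to assemble copies of these into a cover of a complete graph. We conclude with some questions.

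For index two, integer ratios arise from Steiner systems by a construction of Goethals and Seidel \cite{GS}. Coutinho, Godsil, Shirazi and Zhan \cite{CGSZ} observed that this construction fails for odd prime index, because it requires entries equal to $-1$. In the infinite families of regular drackns of index $r>2$ that we know from the literature, the group has prime power order or is abelian, and $\theta/|\tau|$ tends to $0$, $1$ or $\infty$; see \cite{CGSZ,Go,GH}. Klin and Pech \cite{KP} obtain a drackn with $a=1$ from any generalized Hadamard matrix. However, the published generalized Hadamard matrices are all over $p$-groups \cite{EFO}, and it has been conjectured that there are no others (see \cite{Ki}). Theorem \ref{gh} shows that there are.

We draw on several classical ideas. Coloring subspaces goes back to McFarland \cite{Mc} and Dillon \cite{Di}; see also de Launey's weighing matrices \cite{dL} over any group of order $q+1$. Butson \cite{Bu} and Dawson \cite{Da} used quadratic forms to imitate signs. Substitution into orthogonal designs is described in \cite{GeS}. Our final assembly uses the rank one blocks of Kharaghani \cite{Kh}, arranged in the spirit of Wallis \cite{Wa}.

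\section{Structure of regular covers}
Let $G$ be a group of order $r$. The matrices we seek descend to nontrivial quotients of $G$, so we may assume $r\ge3$. We calculate in the semisimple algebra
\[R=\Q G\Big/\Big(\sum_{g\in G}g\Big),\]
extending scalars to $\mathbb{C}$ when convenient. The adjoint $A^*$ is obtained by transposing, inverting group elements and conjugating scalars. A square matrix is \textbf{scaled unitary} with \textbf{norm} $w>0$ if $AA^*=wI$, and then also $A^*A=wI$. This property is preserved by the Kronecker product $A\otimes B=(A\otimes I)(I\otimes B)$.

A \textbf{$G$-matrix} has entries in $G\cup\{0\}$, and it is \textbf{flat} if no entry is zero. A scaled unitary $G$-matrix is a \textbf{weighing matrix}. Its norm, also called its \textbf{weight}, is the number of nonzero entries in each row and column. A flat weighing matrix is a \textbf{generalized Hadamard matrix}. We write $J$ for the all-ones matrix.

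A hermitian $G$-matrix with zero diagonal is a symmetric arc function in the sense of \cite{GLS}. It defines a cover on each of whose fibers $G$ acts regularly.

\begin{lemma}\label{cover}
Let $H$ be a flat hermitian $G$-matrix of order $n$ with diagonal entries $1$. Suppose $(H-\alpha I)(H+\beta I)=0$ for positive integers $\alpha,\beta$. Then $n=\alpha\beta+\alpha-\beta$, and $H-I$ defines a regular drackn with group $G$ and new eigenvalues $\alpha-1$ and $-\beta-1$.
\end{lemma}
\begin{proof}
The diagonal gives the value of $n$. Over $\Z G$, each off-diagonal entry of $H^2-(\alpha-\beta)H$ is a multiple of $\sum g$, with coefficient sum $\alpha\beta$. So nonadjacent vertices in different fibers have exactly $\alpha\beta/r$ common neighbors, and the cover is a drackn by Lemma 3.1 of \cite{GH}. The new eigenvalues come from the nontrivial irreducible representations, which factor through $R$.
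\end{proof}

We will also need a fact about supports. A multiset of subsets of a set is \textbf{regular} if every point lies in equally many members, and \textbf{resolvable} if it is a sum of partitions of the set.

\begin{lemma}\label{resolve}
Let $\mc H$ be a regular multiset of $k$-subsets of a set of size $v=dk$, with $d\ge3$. There is $\eta>0$ with the following property. Suppose positive integers $n_1,\dots,n_N$ can be arranged in groups of $v!$ equal numbers, apart from some whose sum is at most $\eta\sum n_i$. Then $\sum n_i\mc H^{\pi_i}$ is resolvable for some permutations $\pi_i$. In particular this holds when all $n_i=1$ and $N$ is large.
\end{lemma}
\begin{proof}
Work in the free abelian group on the $k$-subsets, modulo the partitions. For $x\in A$ and $y\notin A$, let $A'=(A\setminus x)\cup y$. Exchanging $x$ and $y$ within a partition shows that $A-A'$ is determined by any $k$-set that contains $y$ and is disjoint from $A$. As $d\ge3$, one such set serves for any two choices of $A$. So $A-A'$ depends only on $(x,y)$. It is additive under successive exchanges, and hence has the form $\phi(x)-\phi(y)$. Thus $A-\sum_{x\in A}\phi(x)$ is constant, and a regular multiset is congruent to a multiple of a partition. So $\mc H$ is an integer combination of partitions.

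The multiset $\mc S=\sum_\pi\mc H^\pi$ and the sum of all partitions are both multiples of the set of all $k$-subsets, which is resolvable by Baranyai's theorem \cite{Ba}. Hence $\mc S$ is resolvable, and so is $\mc H+C\mc S$ for some $C$. Now use every permutation once in each group.
\end{proof}

\section{Links}
Let $U\le\Q^S$ and $V\le\Q^T$ have orthogonal projections $P_U$ and $P_V$. A \textbf{link} from $U$ to $V$ with \textbf{norm} $\nu$ is a $G$-matrix $X$, with rows indexed by $n$ copies of $S$ and columns by $n$ copies of $T$, such that
\[XX^*=\nu P_U\otimes I_n,\qquad X^*X=\nu P_V\otimes I_n.\]
Taking direct sums, we may replace $n$ by any multiple. A \textbf{trace} of $X$ is a nonempty intersection of the support of a row with one copy of $T$.

We use two operations. To \textbf{blow up} a set is to repeat each point equally often, with functions extended to be constant on the repeats. Blowing up $S$ or $T$ takes links to links. Next, suppose $X_i$ links $U_i$ to $V_i$, the norms are equal, the $U_i$ are mutually orthogonal, and so are the $V_i$. If $\Pi_i$ are permutation matrices with disjoint supports, then the \textbf{sum} $\sum X_i\otimes\Pi_i$ links $\bigoplus U_i$ to $\bigoplus V_i$. Its traces are those of the $X_i$.

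\begin{lemma}\label{prime}
For any group of order $r\ge2$ there is an integer $e$ such that, for every prime $p$, there is a weighing matrix of weight $p^{2re}$ and order $p^{(2r+2)e}$.
\end{lemma}
\begin{proof}
Let $q=p^e$, where $e$ is a large multiple of $\varphi(r)$, so that $q^2\equiv q \pmod r$.

We claim that each projective space over $\mathbb F_q$ of positive dimension has a partition into collinear $r$-sets and one collinear set $L$ with $r<|L|\le2r$. This is clear for a line. In general, project from a point $O$ and partition the quotient. Over a part of size $k$ lie $k$ coplanar lines through $O$. The lines through a further point of their plane arrange their $kq$ points other than $O$ in a $k\times q$ grid with collinear rows and columns. If $k=r$, use the columns. If $k>r$, the $r$-subsets of a $k$-set generate, modulo $r$, all vectors with sum zero. So by removing $r$-sets from at most $r\binom{2r}{r}$ columns we can leave a multiple of $r$ points in each row but the last. Partition the rows, adding $O$ to the last one. This proves the claim.

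The number of points of $PG(r,q)$ is $1$ modulo $r$, so all but one of them can be partitioned into collinear $r$-sets. View the points as linear forms $\ell$ on $\mathbb F_q^{r+1}$. The 01 matrix of the relation $\ell(x)=\ell(y)$ is $E_\ell=q^r(P_0+P_\ell)$, where $P_0$ projects onto the constants, and $P_0$ and the $P_\ell$ are mutually orthogonal projections with sum $I$. For a collinear set $\{\ell_g:g\in G\}$ we have
\[\sum_g gE_{\ell_g}=q^r\sum_g gP_{\ell_g}.\]
This is a $G$-matrix, since $x-y$ is killed by none, one or all of the $\ell_g$. These matrices and the remaining $E_\ell$ are links of norm $q^{2r}$. Take their sum, using permutation matrices of order $q^{r+1}$.
\end{proof}

We identify a function $f$ on an abelian group with the matrix $(f(x-y))$. The characters diagonalize it, with diagonal entries $\hat f(\chi)=\sum f(z)\chi(z)$. Suppose $f$ is defined on $\mathbb F_q^2$, vanishes at the origin, and equals $c_i$ on the rest of the $i$th line through the origin. For $\chi\ne1$, let $i(\chi)$ index the line in $\ker\chi$. Then
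\begin{equation}\label{plane}
\hat f(\chi)=qc_{i(\chi)}-\sum_i c_i.
\end{equation}
For example, if $r$ divides $q+1$ we may use each element of $G$ equally often. Then $ff^*=q^2I-J$ and $fJ=0$. Bordering $f$ gives a \textbf{conference matrix}: a weighing matrix of order $q^2+1$ whose zeros form the diagonal.

\section{Removing signs}
Define $D(z_1)=(z_1)$ and
\[D(z_1,\dots,z_{t+1})=\pmat{D(z_1,\dots,z_t)&z_{t+1}I\\-z_{t+1}^*I&D(z_1,\dots,z_t)^*}.\]
Each row involves each variable once. If the $z_i$ and their adjoints all commute, then $DD^*=(\sum z_iz_i^*)I$. Our difficulty is that $-1$ is not an element of $G$.

\begin{lemma}\label{sign}
Let $F$ be a finite field and $\epsilon$ a matrix with entries $0,\pm1$. There are an even-dimensional $F$-space $Y$ and functions $t_{uv}:Y\to F$ with the following property. For each additive character $\chi\ne1$ there are unitary matrices $U_u,V_v$ such that, whenever $\epsilon_{uv}\neq0$,
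\[\big(\chi(t_{uv}(y-y'))\big)_{y,y'}=|Y|^{1/2}\epsilon_{uv}U_uV_v.\]
\end{lemma}
\begin{proof}
Fix an anisotropic form $\alpha x^2+xy+\beta y^2$. For each position $(u_0,v_0)$ where $\epsilon$ is negative, take a plane with the form
\[\delta_{uu_0}\alpha x^2+xy+\delta_{vv_0}\beta y^2.\]
Let $(Y,Q_{uv})$ be the orthogonal sum of these planes. Then $Q_{uv}$ is nondegenerate, it is elliptic exactly when $\epsilon_{uv}=-1$, and it can be written as $a_u+b_v$. Completing the square gives
\[\sum_\xi\chi(Q_{uv}(\xi)+\xi\cdot y)=\epsilon_{uv}|Y|^{1/2}\chi(t_{uv}(y)),\]
with $t_{uv}$ independent of $\chi$. Let $U_u$ and $V_v$ be the Fourier multipliers $\chi(a_u(\xi))$ and $\chi(b_v(\xi))$.
\end{proof}

Suppose $(F,+)$ acts by permutation matrices $\Omega(\cdot)$, and the $G$-matrices $A_{uv}$ commute with this action. To \textbf{remove the signs} from $(\epsilon_{uv}A_{uv})$ is to replace each nonzero block by
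\[\big(A_{uv}\Omega(t_{uv}(y-y'))\big)_{y,y'}.\]
The result is a $G$-matrix. If the original is scaled unitary with norm $w$ on the $\chi$-eigenspace of $\Omega$, where $\chi\ne1$, then the result is scaled unitary there with norm $w|Y|$. On the fixed space of $\Omega$, the block $\pm A_{uv}$ becomes $A_{uv}\otimes J$.

\begin{lemma}\label{waring}
For each finite field $F$ there is an integer $c_F$ such that every positive multiple of $c_F$ is the weight of a weighing matrix over $(F,+)$.
\end{lemma}
\begin{proof}
By Lemma \ref{prime} and Kronecker products, there is $h$ such that all $h$th powers are weights. By Hilbert's solution of Waring's problem \cite{Hi}, there is $t$ such that every $k\ge1$ is a sum of $t$ nonnegative $h$th powers. Substitute matrices of these weights, acting on separate tensor factors, into $D(z_1,\dots,z_t)$, and remove the signs. The weight is $k|Y|$, with $Y$ independent of $k$.
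\end{proof}

A link $X$ to $V\le\Q^T$ is \textbf{phased} if the additive group of some finite field $F$ permutes $T$, preserves $V$, and fixes no nonzero vector of $V$. If $(\theta_{uv})$ is a weighing matrix over $(F,+)$, then replacing each group element $\theta_{uv}$ by $X\Omega(\theta_{uv})$ gives a link between the same spaces. Its norm is multiplied by the weight, and its traces are translates of the old ones. By Lemma \ref{waring} we obtain the following principle.
\begin{quote}
$(*)$ Given finitely many phased links, we may make all their norms equal to any prescribed positive multiple of some constant, without changing the sizes of their traces.
\end{quote}

Write $N_T$ for the space of functions on $T$ with sum zero. Call a field \textbf{large} if its order is a square and at least $r^4$. An \textbf{elementary} space of \textbf{type} $F$, where $F$ is large, is a blow-up of $N_F$ placed on a subset of the coordinates. A product of orders of large fields is \textbf{good}. Since $N_{T\times T'}=(N_T\otimes1)\oplus(\Q^T\otimes N_{T'})$, the space $N_T$ is an orthogonal sum of elementary spaces whenever $|T|$ is good.

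Below, a finite probability distribution with rational probabilities is treated as a family with repetitions.

\begin{lemma}\label{elem}
If $F$ is large, of order $q^2$, then $N_F$ is linked to itself with all traces of size $r(q-1)$. Hence any two elementary spaces of the same type are joined by a phased link.
\end{lemma}
\begin{proof}
View $F$ as $\mathbb F_q^2$. Color $\lfloor(q+1)/(r-1)\rfloor$ lines through the origin with each $g\ne1$, leaving $j<r-1$ lines uncolored. Choose at random one line of each color, and let $f$ equal that color on its nonzero points. Let $f$ equal $1$ on the nonzero points of one further line, and zero elsewhere. This further line is a random uncolored line with probability $jr/(q+1)$, and otherwise a random unused colored line.

Every line is used with probability $r/(q+1)$. By \eqref{plane}, for each $\chi\ne1$ all the $\hat f(\chi)$ and their adjoints commute, and the mean of $\hat f(\chi)\hat f(\chi)^*$ is $rq^2/(q+1)$. Also $\hat f(1)=0$. Substitute this family into $D$ and remove the signs.
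\end{proof}

\section{Linking the constant functions}
The methods above do not reach the constant functions. We now link these to functions with sum zero, using the fact that a sum of elements of $G$ can be negative in $R$.

Fix a prime $q\equiv-1\pmod{r(r-1)}$ with $q>r^2$, and let $F=\mathbb F_{q^2}\subset Z=\mathbb F_{q^4}$. The $(q+1)$st powers have cosets $C_0,\dots,C_q$ in $Z\setminus0$, each of size $(q-1)(q^2+1)$. By uniform cyclotomy \cite{BMW}, for each additive character $\chi\ne1$ there is an index $i(\chi)$ such that
\begin{equation}\label{cyclo}
\sum_{z\in C_i}\chi(z)=q-1-q^2\delta_{i,i(\chi)}.
\end{equation}
Color the cosets with the nonidentity elements of $G$, using each equally often. Let $g_\chi$ be the color of $C_{i(\chi)}$. Changing suitable colors to $1$ gives a function $Q$, zero at the origin, that takes each value in $G$ equally often. Then $\hat Q(1)=0$, and $\hat Q(\chi)$ is $-q^2$ or $-q^2g_\chi$ for $\chi\neq1$.

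\begin{lemma}\label{letters}
For each integer $s$ with $-1\le s\le q^2$ there is a family of functions $f:Z\to G\cup\{0\}$, each with sum $s$, such that for $\chi\neq1$ every $\hat f(\chi)$ lies in $\mathbb C[g_\chi]$ and the mean of $\hat f(\chi)\hat f(\chi)^*$ is a rational number independent of $\chi$.
\end{lemma}
\begin{proof}
For $s\ge0$, take the indicator functions of all $s$-subsets.

For $s=-1$, choose at random one coset of each color and one further coset $C$. Let $\kappa$ be $1$ with probability $q^{-2}$ and $0$ otherwise, and let $E$ be a random subset of $C$ of size $1+\kappa$. Let $f$ equal the color on each of the first $r-1$ cosets, $1$ on $C\setminus E$, $\kappa$ at the origin, and zero elsewhere. Its sum is $-1$. By \eqref{cyclo},
\[\hat f(\chi)=-q^2\gamma+\kappa-\hat 1_E(\chi),\]
where $\gamma$ is $g_\chi$, $1$ or $0$ according to the role of $C_{i(\chi)}$. Given that $\gamma=g_\chi$, the mean of $\hat1_E(\chi)$ is $(1+q^{-2})/(q^2+1)=q^{-2}$, which is also the mean of $\kappa$. So the terms in $g_\chi^{\pm1}$ disappear from the mean of $\hat f\hat f^*$. What remains is rational by \eqref{cyclo}. It is independent of $\chi$, because all cosets have the same probabilities for each role.
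\end{proof}

\begin{prop}\label{key}
Given a positive integer $c$, there is a set $B$ of size divisible by $c$ with the following properties, where $S=(F\setminus0)\times B$ and $T=F\times B$.
\begin{enumerate}
\item[(a)] There is a phased link from some $U\le\Q^S$ to some $V\le N_T$.
\item[(b)] The spaces $U^\perp$, $N_B$ and $V^\perp\cap N_T$ are orthogonal sums of elementary spaces. The list of types for the third is the union of the lists for the first two.
\item[(c)] For one summand of $V^\perp\cap N_T$, the size of the traces given by Lemma \ref{elem} divides $|B|$.
\end{enumerate}
\end{prop}
\begin{proof}
We first need a version of $D=D(z_1,\dots,z_t)$ with no zeros. For $t\ge3$, apply Lemma \ref{resolve} to the row supports of a direct sum of $t$ copies of $D$. We get $N$ column permutations of this matrix, with $N$ a power of two, whose row supports split into partitions with $2^{t-1}$ parts. Tensor the $i$th of these matrices with the $i$th row of a real Hadamard matrix of order $N$. All the rows are now orthogonal. Combine the rows of each partition using a real Hadamard matrix of order $2^{t-1}$. The result $D'$ is square, of order $n$ divisible by $t$, has entries $\pm z_i,\pm z_i^*$, and satisfies
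\[D'D'^*=\frac nt\Big(\sum z_iz_i^*\Big)I.\]
Tensoring with copies of the Hadamard matrix $D'(1,\dots,1)$, we may assume $n$ is good.

Next let $b=q\delta_0-1\in\Q^F$ and $M=q(q-1)I-bb^T$. Then $M$ is $q(q-1)$ times a reflection, and its row $0$ is constant. So its other rows are an orthogonal basis of $N_F$. Their entries $s$ lie in $\{-1,q-1,q^2-q-1\}$.

Repeat the three corresponding families of Lemma \ref{letters} so that they have a common size $t$. Take $t$ large, with $t$ and its products with the three means divisible by $c\,r(q^2-1)q^4c_Z$. Substituting in $D'$ gives matrices $D_s$. At every $\chi\ne1$, the matrix $D_s$ is scaled unitary with a norm $\tau_s\le nq^8$ divisible by $q^4c_Z$. Consider
\[\pmat{I\otimes D_s&Q\Theta_s\otimes I\\-Q^*\Theta_s^*\otimes I&I\otimes D_s^*},\]
where $\Theta_s$ is a weighing matrix over $(Z,+)$ of weight $w_s$, whose entries act as translations. At $\chi\ne1$ the blocks commute, so this matrix is scaled unitary with norm $\tau_s+q^4w_s$. Its $2n\times2n$ pattern of signs does not depend on $s$ or $\Theta_s$. Remove the signs using a space $Y$, and call the result $\Gamma_s$.

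Let $O$ be a set of size $n|Y|$ and put $\nu=q^2(q-1)^2|O|^2$. By Lemma \ref{waring} we may choose the $\Theta_s$, all of one order, so that $|Y|(\tau_s+q^4w_s)=\nu$. Thus $\Gamma_s$ is a $G$-matrix indexed by copies of $O\times Z$. It is scaled unitary with norm $\nu$ at each $\chi\ne1$, and at $\chi=1$ it is $sJ$ on each copy of $O$.

Put $B=Z\times O\times Z$, with coordinates $(y,o,z)$. Define $X$ by its blocks
\[X_{(u,y),(v,y')}=\Gamma_{M_{uv}}\,\Omega(vy-uy')\qquad(u\in F\setminus0,\ v\in F,\ y,y'\in Z),\]
where $\Omega$ translates $z$. For $k\in Z$ and $o\in O$, let $N_{k,o}$ be the space of functions $\phi(z+ky)$ on $Z\times\{o\}\times Z$ with $\phi\in N_Z$. These elementary spaces, together with a blow-up of $N_{Z\times O}$, decompose $N_B$ orthogonally.

At $\chi\ne1$, the factor $\chi(vy-uy')$ has rank one. Its frequency in $y$ determines $v$, and its frequency in $y'$ determines $u$. So the pairs $(u,v)$ contribute scaled partial isometries of norm $|Z|^2\nu$, with mutually orthogonal row spaces and column spaces. At $\chi=1$ we get the nonconstant rows of $M$ tensored with an all-ones matrix of order $|Z||O|$, and the norm is again $|Z|^2\nu$. Hence $X$ is a link from $U$ to $V$, where
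\[U=\Q^{F\setminus0}\otimes\Big(\langle1_B\rangle\oplus\bigoplus_{k\in F,\,o}N_{k,o}\Big),\qquad
V=(N_F\otimes1_B)\oplus\Big(\Q^F\otimes\bigoplus_{k\in F\setminus0,\,o}N_{k,o}\Big).\]
The translations of $(v,z)$ preserve $V$ and fix no nonzero vector of it. This proves (a).

The space $U^\perp$ consists of $q^2-1$ blow-ups of $N_{Z\times O}$ and $(q^2-1)(q^4-q^2)|O|$ spaces $N_{k,o}$. For $V^\perp\cap N_T$ these numbers are $q^2$ and $q^2(q^4-q^2+1)|O|$. The differences are $1$ and $q^4|O|$, which proves (b). For (c), the traces on $N_{k,o}$ have size $r(q^2-1)|Z|$.
\end{proof}

\begin{corollary}\label{free}
With $T$ as above, there are a set $S'$ and orthogonal decompositions $\Q^{S'}=\bigoplus U_i$ and $(N_T)^{|S|}=\bigoplus V_i$, with a phased link from each $U_i$ to $V_i$. Each $V_i$ lies in one copy of $N_T$, and one of the links has all its traces of the same size, which divides $|T|$.
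\end{corollary}
\begin{proof}
Let $S'$ consist of $|S|$ copies of $S$, with each point of one copy blown up to a copy of $B$. Up to blowing up, $\Q^{S'}$ is the sum of $|S|$ copies each of $U$, $U^\perp$ and $N_B$. Apply Proposition \ref{key} and Lemma \ref{elem}.
\end{proof}

\begin{theorem}\label{sim}
\begin{enumerate}
\item[(a)] There is an integer $c(G)$ such that every positive multiple of $c(G)$ is the weight of a weighing matrix over $G$.
\item[(b)] For each square matrix $\epsilon$ with entries $0,\pm1$ there is a 01 matrix $\epsilon'$ with the following property. If $(\epsilon_{uv}A_{uv})$ is scaled unitary, where the $A_{uv}$ are flat $G$-matrices of order $b$, then there is a weighing matrix $(\epsilon'_{uv}A'_{uv})$, where the $A'_{uv}$ are flat of order $b$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\Lambda$ consist of $|S|$ copies of $T$ and $|S|-1$ copies of $S$. The constant functions on the copies of $T$ span a blow-up of $\Q^S$. So $\Q^\Lambda$ is an orthogonal sum of $|S|$ copies of $V$, of $|S|$ copies of $U$ (one blown up), and of elementary spaces. Pair the copies of $U$ and $V$, and link each pair in both directions. Link each elementary space to itself. Each of these links, or its adjoint, is phased. By $(*)$, their sum proves (a).

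For (b), let $X$ be one of the phased links, with norm $\nu$. Tensor each $A_{uv}$ with the identity matrix on the columns of $X$, and remove the signs. The resulting matrix $\widetilde A$ preserves the target space of $X$ and is scaled unitary on it. So $(I\otimes X)\widetilde A$ links the same spaces as $X$, with norm $\nu|Y|w$, where $w$ is the norm of $(\epsilon_{uv}A_{uv})$. It consists of flat and zero blocks of order $b$, in a pattern determined by $X$ and $\epsilon$. Now equalize the numbers $\nu|Y|$ as in $(*)$, and take the same sum as before.
\end{proof}

\section{Weighing matrices with flat blocks}
To apply Theorem \ref{sim}(b) we need orthogonal rows whose signs agree.

\begin{lemma}\label{twins}
There is a scaled unitary matrix with entries in $\{0\}\cup\pm G$ whose rows can be paired so that paired rows have the same support and the same signs.
\end{lemma}
\begin{proof}
Let $q\equiv-1\pmod{r(r-1)}$ be a large prime. Color the lines through the origin of $\mathbb F_q^2$ with the nonidentity elements of $G$, equally often. An \textbf{assignment} gives each line its own color, $1$ or $0$, and defines a function as in \eqref{plane}. For $\chi\ne1$, let $g$ be the color of $\ker\chi$ and $\gamma$ its assigned value.

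We construct a family of pairs $(E,U)$ of functions with the same support and signs. The matrix $\left(\begin{smallmatrix}E&U\\U&E\end{smallmatrix}\right)$ has Fourier coefficients $z_\pm=\hat E\pm\hat U$. These will lie in $\mathbb C[g]$ for $\chi\ne1$, and be rational for $\chi=1$. It suffices to make $\sum z_\pm z_\pm^*$ a scalar independent of $\chi$ and of the sign, since we can then substitute these matrices in $D$. We mix three distributions, with rational weights $1$, $x$ and $y$.

\begin{enumerate}
\item Let $Q$ be a random assignment using each element of $G$ on $(q+1)/r$ lines, and let $h$ be a random point with $Q(h)=1$. Let $\kappa$ be $-1$ with probability $\pi$ and $0$ otherwise. Let $E$ equal $\kappa$ at $0$ and $h$, and $Q$ elsewhere. Put $U(z)=E(h-z)$. With $\omega=\chi(h)$,
\[z_-=(1-\omega)(q\gamma+1),\qquad z_+=(1+\omega)(q\gamma-1+2\kappa).\]
At $\chi=1$ the values are $0$ and $4\kappa-2$.
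\item Let $U$ be a random assignment using each element of $G$ once, and let $E$ be the indicator function of its support. Change both to $-1$ at the origin. Writing $|\gamma|$ for $0$ if $\gamma=0$ and for $1$ otherwise,
\[z_-=q(|\gamma|-\gamma)-r,\qquad z_+=q(|\gamma|+\gamma)-r-2.\]
At $\chi=1$ the values are $r(q-1)$ and $r(q-1)-2$.
\item Take the difference of two random pairs of the second kind that use disjoint sets of lines. Up to sign, $z_\pm=q(|\gamma|\pm\gamma)$. At $\chi=1$ both values are $0$.
\end{enumerate}

For $\chi\ne1$ the weighted sum of the means of $z_\pm z_\pm^*$ has the form $A_\pm+B_\pm(g+g^{-1})$. The coefficients are rational, and independent of $\chi$ by symmetry. In the first distribution, $\gamma=g$ has probability $(r-1)/r$, and $\omega$ then has mean $-1/(q-1)$. In the other two, $\gamma=g$ has probabilities $(r-1)/(q+1)$ and $2(r-1)/(q+1)$. So $B_-=0$ and $B_+=0$ become
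\begin{align}
x(q-r)+2yq&=\frac{2q(q+1)}{r(q-1)},\label{b1}\\
x(q-r-2)+2yq&=\frac{2(q-2)(q+1)(1+2\pi)}{r(q-1)}.\label{b2}
\end{align}
We also ask that the sum for $z_-$ at $\chi=1$ equal $A_-$. This is the linear equation
\begin{equation}\label{b3}
xr^2(q-1)^2=A_-=2q^2+O(q)+O(q)x+O(q)y.
\end{equation}
As $q\to\infty$, the solution of \eqref{b1} and \eqref{b3} has $x\to2/r^2$ and $y\to1/r-1/r^2$. Subtracting \eqref{b1} from \eqref{b2} gives $q\pi\to1-1/r$. So for large $q$ these are admissible parameters, and the sum for $z_-$ is constant.

At $\chi=1$, the sum for $z_-$ exceeds that for $z_+$ by $4x(r(q-1)-1)-4-32\pi$, which is positive and $O(q)$. The means of $\sum_zE(z)U(z)^*$ in the three distributions are $-1+2\pi$, $1$ and $0$, the first because $QQ^*=q^2I-J$. By Parseval's identity, the total excess over all characters is $4q^2(1-2\pi-x)$. Hence $A_->A_+$ for large $q$.

Finally, adding pairs with $E=U$ increases only the sums for $z_+$. The constant function contributes only at $\chi=1$. The functions $\delta_0-\delta_h$, with $h\neq0$, together contribute equally at all $\chi\ne1$ and nothing at $\chi=1$. Suitable rational weights of these remove both deficits.
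\end{proof}

\begin{corollary}\label{blocks}
For every $b$ there is a weighing matrix made of flat and zero blocks of order $b$. For the orders $b=p^2+1$, with $p\equiv-1\pmod r$ prime, the pattern of blocks can be chosen independently of $p$.
\end{corollary}
\begin{proof}
Let $z_1,\dots,z_t$ be the cyclic shifts of order $b$. In the second case, take instead a conference matrix and $I$. Add zero matrices so that $t$ is a power of two, and read subscripts modulo $t$. Each $D_j=D(z_{j+1},\dots,z_{j+t})$ is scaled unitary with norm $b$.

A Kronecker power of the matrix of Lemma \ref{twins} has rows $f_{ij}$, with $j\in\Z_t$, whose supports and signs depend only on $i$. Let $w$ be its norm. For permutation matrices $\Pi_i$ with disjoint supports, form
\[\sum_{i,j}\Pi_i\otimes\big((f_{ij}^*\otimes I)D_j(f_{ij}\otimes I)\big).\]
The $f_{ij}$ are orthogonal and $\sum f_{ij}^*f_{ij}=wI$, so this is scaled unitary with norm $w^2b$. Each nonzero block of order $b$ is $\pm\sum_j g_jz_jh_j$ or $\pm\sum_jg_jz_j^*h_j$, with $g_j,h_j\in G$, and so is flat up to sign. The pattern of signs depends only on $t$. Apply Theorem \ref{sim}(b).
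\end{proof}

\section{Generalized Hadamard matrices}
Call $V\le\Q^\Delta$ \textbf{resolvable of weight $w$} if $V\otimes R$ has a nonempty finite family of orthogonal bases, consisting of $G$-vectors with $w$ nonzero entries, whose supports together form a resolvable multiset.

\begin{lemma}\label{split}
There is an orthogonal decomposition $\Q^\Delta=P\oplus N$ into two nonzero subspaces that are resolvable of the same weight.
\end{lemma}
\begin{proof}
Choose $T$ as in Corollary \ref{free}, and let $\ell$ be its special trace size. Choose a second such set $T'$ with $|T|!$ dividing $|T'|$. A \textbf{cell} is a copy of $T^k\times T'$, of size $\beta$. The set $\Delta$ will be a union of cells, $P$ the space of functions constant on each cell, and $N=P^\perp$.

On one cell, $N$ is a sum of copies of $N_T$ blown up by factors $|T|^j$ with $j<k$, and one copy of $N_{T'}$ blown up by $|T|^k$. Take enough cells, apply Corollary \ref{free} and $(*)$, and sum the links. The rows form an orthogonal basis of $N$ on some number $n$ of cells, with a weight $w$ that we may take divisible by $\beta c(G)$. A row meets a cell in the empty set or in a trace of one of the links.

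The total size of the traces from each link is proportional to the dimension of its target. So the traces of size $\ell$ make up at least a fraction $\eta>0$ of the total, with $\eta$ independent of $k$. The traces from $T'$ make up a fraction at most $|T|^{-k}$, and their sizes are multiples of $|T|^k=\beta/|T'|$. Choose $k$ with $|T'||T|^{-k}<\eta$. Then there are enough traces of size $\ell$ to bring each trace from $T'$ up to total size $\beta$. All remaining traces have sizes dividing $\beta$. Hence the traces of $\beta$ copies of the basis can be packed exactly into some number $h$ of bins of size $\beta$.

Now take $hn$ cells, indexed by pairs $(\text{bin},i)$ with $i\in\Z_n$. For each of the packed vectors and each $i$, place its trace on the $j$th original cell in the cell $(\text{its bin},i+j)$. This partitions the $hn$ cells into images of the supports under the group of all permutations preserving the cell structure. Each support is used $\beta n$ times. This group preserves $N$, and $h$ disjoint copies of our basis form a basis of $N$. Summing over the group shows that $N$ is resolvable.

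Replacing $\Delta$ by disjoint copies of itself, we can index by the cells a weighing matrix of weight $w/\beta$ whose row supports satisfy Lemma \ref{resolve}. Its blow-up shows that $P$ is resolvable of weight $w$.
\end{proof}

The idea of the next proof is that two factors resolve each other. Rows with equal supports allow us to use many bases of $P$ and $N$. The choice between $P$ and $N$ does not depend on those bases, so it can in turn select a permutation of the supports.

\begin{prop}\label{res}
There are integers $d$ and $w_0$, with $d\mid w_0$, such that for every large prime $p\equiv-1\pmod r$ there is a weighing matrix of weight $w_0(p^2+1)$ whose row supports split into partitions with $d$ parts. The number of distinct partitions is bounded independently of $p$.
\end{prop}
\begin{proof}
Let $\Psi$ be the matrix of Corollary \ref{blocks} with blocks of order $p^2+1$, and let $\mc H$ be the multiset of row supports of its fixed pattern. After taking direct sums, Lemma \ref{resolve} applies to $\mc H$.

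Take $P$, $N$ and their weight $w$ from Lemma \ref{split}, with $L$ bases each. The space $\Q^{\Delta^k}$ is the orthogonal sum of the $2^k$ tensor products $V$ of copies of $P$ and $N$. Each is resolvable of weight $w^k$, with $L^k$ bases. Group the spaces $V$ by their number of factors $N$. There are $k+1$ classes, and each $\dim V$ is an exponentially small fraction of $|\Delta|^k$. So for large $k$, Lemma \ref{resolve} gives permutations $\pi_V$ such that
\begin{equation}\label{sectors}
\sum_V(\dim V)\,\mc H^{\pi_V}\quad\text{is resolvable.}
\end{equation}

Fix this $k$. Let $\Phi$ be a weighing matrix whose rows fall into groups of $L^k$ with equal supports. By taking direct sums, we may assume its order is an integer multiple, at least three, of its weight. Let $d$ be the product of $(|\Delta|/w)^k$ and the ratios of order to weight for $\Phi$ and $\Psi$. Tensoring $\Phi$ with the matrix of Lemma \ref{prime} for a prime $\ell$ multiplies $d$ by $\ell^{2e}$ and the weight by $\ell^{2re}$. So we may assume $d$ divides the weight of $\Phi$. Let $\mc K$ contain one support from each group of rows of $\Phi$. For large $p$, Lemma \ref{resolve} gives $p^2+1$ permutations $\rho_j$ such that $\sum_j\mc K^{\rho_j}$ is resolvable.

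Our rows are all the vectors $x\otimes\phi\otimes\psi$ obtained as follows. Choose $V$. Choose a row $\psi$ of $\Psi^{\pi_V}$, say the $j$th in its block. Choose a row $\phi$ of $\Phi^{\rho_j}$, say the $i$th in its group. Choose $x$ in the $i$th basis of $V$. Vectors from different $V$ are orthogonal, because the projections onto these spaces are rational. For fixed $V$, orthogonality follows by evaluating the inner product first in $\psi$, then in $\phi$, then in $x$; this order does not require $G$ to be abelian. Counting rows, we have a weighing matrix.

For fixed $V$, the supports are the products of a blown-up member of $\mc H^{\pi_V}$ with a member of a resolvable multiset on the other two factors. This multiset consists of $C\dim V/(\dim P)^k$ partitions, where $C$ is independent of $V$. By repeating the $L$ bases at the outset, we may assume $(\dim P)^k$ divides $C$. Take a resolution of the corresponding multiple of \eqref{sectors}, and over each set in it place a different one of these partitions. This resolves all the supports. Every support is a union of blocks of $p^2+1$ columns, and the number of these blocks is fixed. This gives the last claim.
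\end{proof}

\begin{theorem}\label{gh}
For every finite group $G$ there is a multiple $c_0$ of $r$ such that a generalized Hadamard matrix of order $c_0(p^2+1)$ exists over $G$ for every large prime $p\equiv-1\pmod{c_0}$.
\end{theorem}
\begin{proof}
Take a matrix from Proposition \ref{res}, of weight $w$. Its rows fall into $w$ classes, the supports in each class forming a partition. Divide the classes into $m=w/d$ bundles of $d$ classes, indexed by $\Z_m$. Call a bundle pure if its classes all give the same partition. We can make all but a bounded number $b$ of the bundles pure, and give the others the indices $0,\dots,b-1$. If $p$ is large, then for each $i$ one of the bundles $i$ and $i+b$ is pure.

Match the $d$ rows of that pure bundle which are supported on the $j$th part with the $d$ rows in the $j$th class of the other bundle. Let $H_i=\sum x^*y$, summed over matched rows $x$ in bundle $i$ and $y$ in bundle $i+b$. The supports of the summands are rectangles that partition all the positions, so $H_i$ is flat. By orthogonality, $H_iH_j^*=0$ for $i\ne j$, and $\sum_iH_iH_i^*=w\sum_xx^*x=w^2I$. Thus $(H_{u+v})$ is a generalized Hadamard matrix. Fix one such matrix. Its order $\sigma_0$ is divisible by $d$, and by $r$ since its rows are orthogonal.

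Label its rows $y_{uj}$, with $1\le u\le\sigma_0/d$ and $1\le j\le d$. For any large $p$, let $x_{v1},\dots,x_{vd}$ be the $v$th class in Proposition \ref{res}. The matrix with $(u,v)$ block $\sum_jx_{vj}^*y_{uj}$ is flat and square, of order $\sigma_0w_0(p^2+1)$. The same calculation shows that it is scaled unitary.
\end{proof}

Passing through $G\times\Z_{210}$, we may assume that $210$ divides $c_0$.

\begin{corollary}\label{residue}
Let $M$ be coprime to $c_0$ and let $u$ be a unit modulo $M$. For all large $N$ there is a generalized Hadamard matrix over $G$ whose order is divisible by $c_0^N$ and congruent to $u$ modulo $M$.
\end{corollary}
\begin{proof}
Let $\ell^i$ exactly divide $M$, with $\ell$ prime, so $\ell>7$. Let $E$ be the set of units modulo $\ell^i$ of the form $x^2+1$ with $x$ a unit. By Hensel's lemma, $E$ is a union of at least $(\ell-3)/2>(\ell-1)/3$ classes modulo $\ell$. It contains both squares and nonsquares, since $\sum_x\big(\frac{x^2+1}{\ell}\big)=-1$. So $E$ lies in no coset of a proper subgroup, and for all large $N$ every unit is a product of $N$ members of $E$. By Dirichlet's theorem there are large primes $p_j\equiv-1\pmod{c_0}$ with $\prod_{j=1}^Nc_0(p_j^2+1)\equiv u\pmod M$. Take a Kronecker product.
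\end{proof}

\section{Covers of complete graphs}
We first build two sparse matrices with the same eigenvalues but different diagonals.

\begin{lemma}\label{pair}
Let $p$ be a prime. Suppose $G$ has a weighing matrix of weight $s$ and order $v$, and one of weight $s+1$ whose order is a power of $p$. Let $a+1=2j(s+1)$ with $j\ge1$. Then there are hermitian $G$-matrices $A_0$ and $A_1$ with
\[(A_i-asI)(A_i+sI)=0,\]
where $A_i$ has all diagonal entries $i$. Up to powers of $p$, their orders are $(a+1)v$ and $2js$.
\end{lemma}
\begin{proof}
Let $w_1,\dots,w_v$ be the rows of the first matrix, and let $P>av$ be a power of $p$. Index the $v\times v$ blocks of $A_0$ by $\{0,\dots,a\}\times\Z_P$. For $i\ne i'$, put $w_k^*w_k$ in the position $((i,z+ik),(i',z+i'k))$. These positions are distinct, and all other blocks are zero. In the basis given by the $w_k$, the matrix $A_0$ is $s$ times the adjacency matrix of a disjoint union of copies of $K_{a+1}$.

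For $1\le u\le2js$, let $W_u$ be the second matrix acting on the $u$th factor of a tensor power. Let $A_1$ have diagonal blocks $I$ and other blocks $W_uW_{u'}^*$. It is unitarily similar to $(I+(s+1)(J-I))\otimes I$, whose eigenvalues are $1+(s+1)(2js-1)=as$ and $-s$.
\end{proof}

We use the following case of a theorem of Barber, K\"uhn, Lo and Osthus \cite{BKLO}. Let $\Gamma$ be a $k$-regular graph, with $k\geq1$. There is $\eta>0$ such that, for large $m$, a graph on $m$ vertices with minimum degree at least $(1-\eta)m$ is an edge-disjoint union of copies of $\Gamma$, provided that its degrees are divisible by $k$ and its number of edges is divisible by that of $\Gamma$.

\begin{theorem}\label{main}
For every nontrivial finite group $G$ there is an infinite arithmetic progression of positive integers $a$ with the following property. For infinitely many $t$, the complete graph on $t(at+a-1)$ vertices has a regular distance-regular antipodal cover with group $G$ and new eigenvalues $at-1$ and $-t-1$.
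\end{theorem}
\begin{proof}
Choose a prime $p$ not dividing $c_0c(G)$. By Lemma \ref{prime} and Kronecker powers, there is a weighing matrix whose order and weight $s+1$ are powers of $p$, with $c(G)\mid s$. By Theorem \ref{sim}(a) there is one of weight $s$, say of order $v$. Let $v_0$ be the largest divisor of $v$ composed of primes dividing $c_0$. Our progression is
\[a\equiv1\pmod{4c_0v_0s},\qquad a\equiv-1\pmod{s+1}.\]
Then $a+1=2j(s+1)$, with $j$ coprime to $c_0s$. Take $A_0$ and $A_1$ from Lemma \ref{pair}. The diagonals of their quadratic equations show that their underlying graphs $\Gamma_0$ and $\Gamma_1$, without loops, are regular with valencies $as^2$ and $as^2+as-s-1$.

By Corollary \ref{residue} there are generalized Hadamard matrices of arbitrarily large order $\sigma$ such that
\begin{itemize}
\item $2v_0$ divides $\sigma$;
\item $as\sigma\equiv1-a$ modulo a prescribed power of each prime dividing $jp$;
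\item $\sigma\equiv1$ modulo a prescribed power of each prime dividing $v$ but not $c_0jp$.
\end{itemize}
The second condition asks for a unit, because $a\equiv-1$ modulo these primes. Put
\[m=s(as\sigma+a-1).\]
If the prescribed powers are large enough, the order of $A_1$ divides $m$ and the order of $A_0$ divides $m(\sigma-1)$.

Cover the vertices of $K_m$ by disjoint copies of $\Gamma_1$. The remaining edges form a regular graph of valency
\[m-1-(as^2+as-s-1)=as^2(\sigma-1).\]
For large $\sigma$, the theorem quoted above decomposes it into copies of $\Gamma_0$. Label each copy $C$ by its matrix $A_0$ or $A_1$, with entries $C_{uu'}$. Every vertex $u$ lies in one copy of $\Gamma_1$ and $\sigma-1$ copies of $\Gamma_0$. Assign to these $\sigma$ copies the distinct rows $x_{u,C}$ of a generalized Hadamard matrix of order $\sigma$, and define a block matrix $H$ by
\[H_{uu'}=\sum_{C\ni u,u'}x_{u,C}^*\,C_{uu'}\,x_{u',C}.\]
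Exactly one summand is nonzero, so $H$ is flat. It is hermitian, and its diagonal entries are $1$. In the orthogonal basis given by the $x_{u,C}$, it is the direct sum of the matrices $\sigma C$. With $t=s\sigma$ we therefore have $(H-atI)(H+tI)=0$, and Lemma \ref{cover} completes the proof.
\end{proof}

\textbf{Remark:} The count of common neighbors in Lemma \ref{cover} works for any transitive action of $G$. So every transitive permutation group of degree at least two is generated by a normalized arc function of a drackn with these eigenvalues. When $G$ is cyclic of order $r$, a faithful character turns $H+tI$ into the Gram matrix of an equiangular tight frame. Its off-diagonal entries are $r$th roots of unity, and its redundancy is $(a+1)t/(t+1)$.

\section{Further questions}
We have shown that no group is excluded as the covering group of a drackn, and that no group forces the new eigenvalues to be balanced. Much remains open about the parameters.
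\begin{itemize}
\item Which integers $a$ occur in Theorem \ref{main}? Some congruence condition is needed. A cyclic drackn with $r>2$ has $r\mid n$, by Theorem 9.2 of \cite{GH}. Together with the integrality of the multiplicities, this shows that no odd prime divides both $r$ and $a+1$.
\item Our limiting ratios $\theta/|\tau|$ are integers. Is every positive real number a limiting ratio for every group? A version of Lemma \ref{pair} for other ratios, with similar control of the orders, would be the main step.
\item Our constants are enormous. Is there a generalized Hadamard matrix over $G$ whose order is polynomial in $|G|$? Is there one of every order divisible by a constant depending on $G$?
\end{itemize}

\end{document}
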